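\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Om}{\Omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[AUGMENTED HESSIAN EQUATIONS]
{ON THE LOCAL THEORY OF AUGMENTED HESSIAN EQUATIONS WITH NON-SMOOTH DATA}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove interior $C^{1,\alpha}$ estimates for $k$-Hessian equations whose right hand side lies between positive constants, and interior Schauder estimates when it is H\"older continuous. The right hand side may depend on the gradient, and the Hessian may be augmented by any matrix function satisfying condition A3w, with no monotonicity in the solution variable. These estimates are of Pogorelov type. Under the strict condition A3 they are purely local, and an upper bound for the right hand side already yields the optimal exponent $\alpha=1/(2k-1)$. In particular, continuous viscosity solutions of the positive $\sigma_k$-Yamabe equation are smooth.
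\end{abstract}

\maketitle

\section{Introduction}

This paper is concerned with the question whether the interior regularity theory of Monge-Amp\`ere equations with bounded or H\"older continuous data has a counterpart for $k$-Hessian equations. We give an affirmative answer for the $C^{1,\alpha}$ and $C^{2,\beta}$ theories. Our starting point is the method by which Trudinger \cite{T} removed a monotonicity condition from the local theory of generated Jacobian equations.

First we describe the equations. Let $2\le k\le n$, let $S_k(W)$ be the $k$-th elementary symmetric function of the eigenvalues of a symmetric $n\times n$ matrix $W$, and let $\Ga_k=\{S_1,\dots,S_k>0\}$. On a ball $U\subset\RR^n$ we fix a Riemannian metric $g\in C^2(\bar U)$ and a symmetric matrix function $A\in C^2(\bar U\times\RR\times\RR^n)$. Writing $E=g^{-1/2}$, we consider in a domain $\Om\subset U$ the \emph{augmented Hessian equation}
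\begin{equation}\label{eq}
S_k(\MM u)=B(\cdot,u,Du),\qquad \MM u:=E\,[D^2u-A(\cdot,u,Du)]\,E,
\end{equation}
where $B$ is continuous. A function $u\in C^2(\Om)$ is \emph{admissible} if $\MM u\in\bar\Ga_k$. Solutions are understood in the viscosity sense, recalled in Section 2, which includes admissible classical solutions. The standard $k$-Hessian equation is the case $E=I$, $A=0$. The equations of optimal transportation and geometric optics have $k=n$, and in conformal geometry every $k$ occurs.

As in \cite{MTW,T}, the matrix $A=A(x,u,p)$ is called \emph{regular}, (\emph{strictly regular}), if it satisfies

\medskip
\noindent{\bf A3w} ({\bf A3})\qquad\qquad
$D_{p_lp_m}A_{ij}\,\xi_i\xi_jq_lq_m\ge0,\quad(>0),$
\medskip

\noindent for all non-zero $\xi,q\in\RR^n$ with $\xi\cdot q=0$. We never assume the monotonicity $D_uA\ge0$, which is called A4w in \cite{T}.

For $k=n$ and $A=0$, the $C^{1,\alpha}$ and $C^{2,\beta}$ estimates are due to Caffarelli \cite{C2,C3}. They were extended to optimal transportation in \cite{Loe,Liu,LTW,FKM} and to generated Jacobian equations in \cite{GK,Ra}; see \cite{HW,JLLS} for recent boundary estimates. These theories rest on the convexity of sections and on the invariance of the determinant, neither of which is available when $k<n$.

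For $k<n$ the classical estimates come from differentiating the equation, \cite{CNS,Wa}. Chou and Wang \cite{CW} proved a Pogorelov estimate for $A=0$ and $B=B(x,u)\in C^{1,1}$. General smooth dependence of $B$ on $Du$ has been treated for special values of $k$, or for solutions with additional convexity, as in \cite{GRW,LRW,RW}. For augmented equations with $B\in C^2$, Jiang and Trudinger \cite{JT1,JT2} obtained local second derivative bounds under A3, and global ones under A3w with barrier and convexity hypotheses. The case $k=2$, $A=0$, where purely interior estimates can hold, has its own rapidly growing literature, (see for example \cite{SY}), and we claim no priority for it. For $2<k<n$ the following theorem is, to the best of our knowledge, new even when $A=0$. We write $|u|_1=\sup_\Om(|u|+|Du|)$.

\begin{thm}\label{T1}
Let $A$ satisfy A3w. Let $u\in C^{0,1}(\bar\Om)$ be a solution of \eqref{eq} and let $u_0\in C^2(\Om)\cap C^{0,1}(\bar\Om)$ be admissible, with $u<u_0$ in $\Om$, $u=u_0$ on $\partial\Om$ and $|u|_1,|u_0|_1\le C_0$. Suppose that $0<\Lambda_0\le B\le\Lambda$ for $|u|,|p|\le C_0$.

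{\rm(i)} If $0<\alpha<\sqrt{\Lambda_0/\Lambda}$ and $\operatorname{diam}\Om<\delta$, then $u\in C^{1,\alpha}(\Om)$.

{\rm(ii)} If $B\in C^{0,\beta}$, $0<\beta<1$, and $\operatorname{diam}\Om<\delta$, then $u\in C^{2,\beta}(\Om)$.

\noindent Here $\delta>0$ depends only on $n,k,g,A,C_0,\Lambda/\Lambda_0$ and on $\alpha$, respectively $\beta$. For $h>0$, the corresponding norm of $u$ on $\{u_0-u>h\}$ is bounded in terms of these quantities, $h$, $\Lambda$ and, in case {\rm(ii)}, the H\"older norm of $B$ for $|u|,|p|\le C_0$.
\end{thm}

For the standard $k$-Hessian equation the restriction on the diameter is removed by scaling, (Corollary \ref{hess}). Some hypothesis such as the existence of $u_0$ is needed when $k\ge3$, by the examples of Pogorelov and Urbas \cite{U1}. Under A3 it can be dropped.

\begin{thm}\label{T2}
Let $A$ satisfy A3 and let $u\in C^{0,1}(\bar\Om)$, $|u|_1\le C_0$.

{\rm(i)} If $0\le S_k(\MM u)\le\Lambda$, then $u\in C^{1,1/(2k-1)}(\Om)$.

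{\rm(ii)} If $u$ solves \eqref{eq} with $B>0$, $B\in C^{0,\beta}$, $0<\beta<1$, then $u\in C^{2,\beta}(\Om)$.

\noindent The norms on $\Om'\subset\subset\Om$ are bounded in terms of $n,k,g,A,C_0$, $\operatorname{dist}(\Om',\partial\Om)$ and, respectively, $\Lambda$, or $\beta$ together with the infimum and H\"older norm of $B$ for $|u|,|p|\le C_0$. In general the estimate in {\rm(i)} fails for every larger exponent.
\end{thm}

For $k=n$ the exponent in (i) is the one found by Liu \cite{Liu} in optimal transportation.

We take two devices from \cite{T}. The first is to slide a comparison function until a height function has a zero maximum, (Lemmas 2.1 and 2.3 there). The second is to treat the dependence of $A$ on $u$ as an error of unknown sign and absorb it, on a small section, by the barrier $|x|^2$, (Lemma 3.3 there). Since our equation cannot be differentiated, we apply them to the height of a chord above the graph of $u$. Such functions go back to the concavity maximum principle of Korevaar \cite{Ko} and the semiconcavity estimates of Ishii and Lions \cite{IL}. The gain comes from moving the intermediate point along the chord. This produces a large matrix of rank one, along which $S_k$ is affine, and it outweighs the oscillation of $B$.

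Section 2 contains the variational formulae and matrix inequalities. In Section 3 we prove the two theorems. In Section 4 we treat merely continuous solutions, the applications to Hessian equations and conformal geometry, and the sharpness in Theorem \ref{T2}. We do not consider boundary or $W^{2,p}$ estimates, and we do not claim that the exponent in Theorem \ref{T1}(i) is optimal.

\section{Concavity along chords}

We write $W[\xi]=W\xi\cdot\xi$ and $|W|^2=\tr W^2$. The following facts are standard, \cite{CNS,Wa}. The cone $\Ga_k$ is open and convex, it contains the positive matrices, and $S_k=0$ on its boundary. On $\bar\Ga_k$ the function $S_k^{1/k}$ is concave, so that $S_k(W+W')\ge S_k(W)$ for $W,W'\in\bar\Ga_k$. Deleting an eigenvalue maps $\Ga_k$ into $\Ga_{k-1}$. If $W\in\Ga_k$ has eigenvalues $\lambda_i$, then $F=DS_k(W)$ has the same eigenvectors, with eigenvalues $F_i=S_{k-1}(\lambda|i)>0$, where $(\lambda|i)$ indicates that $\lambda_i$ is deleted. Finally, $S_k$ is affine along lines of rank one.

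Our hypotheses are invariant under affine changes of $x$. We may therefore suppose that $E(0)=I$ and that $\Om$ is an open subset of $B_\delta=B_\delta(0)$, with $\delta\le1/2$. Since $|W|\le\tr W$ in $\bar\Ga_2$, we can take $\delta$ so small that
\begin{equation}\label{trace}
|X|\le2\tr X\qquad\text{whenever } E(x)XE(x)\in\bar\Ga_k,\ x\in\Om.
\end{equation}

Let $f_\pm\ge0$ be continuous. A continuous function $u$ satisfies $S_k(\MM u)\ge f_-$ if, at each point where a $C^2$ function $\varphi$ touches $u$ from above,
\begin{equation}\label{sub}
\MM\varphi\in\bar\Ga_k\quad\text{and}\quad S_k(\MM\varphi)\ge f_-.
\end{equation}
It satisfies $S_k(\MM u)\le f_+$ if, at each point where $\varphi$ touches $u$ from below,
\begin{equation}\label{super}
\MM\varphi\notin\Ga_k\quad\text{or}\quad S_k(\MM\varphi)\le f_+.
\end{equation}
Solutions of \eqref{eq} are defined by taking $f_\pm=B(\cdot,\varphi,D\varphi)$. Both conditions are closed, and \eqref{super} persists when $D^2\varphi$ is decreased.

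Let $\OO$ be the open set of $(x,y,t)$ such that $x\ne y$, $[x,y]\subset\Om$ and $0<t<1$. On $\OO$ we set
$$z=(1-t)x+ty,\quad d=|y-x|,\quad e=(y-x)/d,\quad w=t(1-t),$$
and consider the \emph{height function}
\begin{equation}\label{G}
G=(1-t)u(x)+tu(y)-v(z)-\Phi,\qquad \Phi=\Psi(t,d)\,\zeta(z).
\end{equation}
Here $\zeta(z)=\hat\zeta(z,v(z))$. Near the point considered, $\Psi$ and $\hat\zeta$ are positive $C^2$ functions and $\hat\zeta$ is non-decreasing in its last variable. The first lemma allows us to compute as if $u$ and $v$ were smooth.

\begin{lem}\label{jets}
Let $u,v$ be Lipschitz, with $S_k(\MM u)\ge f_-$ and $S_k(\MM v)\le f_+$, where $A$ need only be continuous. Let $G$ have a local maximum at $(x,y,t)\in\OO$. For each $\eps'>0$ we can replace $u$ near $x$, $u$ near $y$ and $v$ near $z$ by quadratic polynomials, with the same values at these points and gradients there bounded by the Lipschitz constants, so that \eqref{sub} holds at $x$ and $y$, \eqref{super} holds at $z$, and $DG=0$, $D^2G\le\eps'I$ at $(x,y,t)$.
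\end{lem}

Let $X,Y,Z$ be the Hessians of these polynomials. Subscripts on $\Phi$ will denote derivatives with $z$ held fixed, and we put
\begin{equation}\label{MN}
\ell=D\log\zeta(z),\qquad M=-\Phi_{tt}/d^2,\qquad N=\Phi_d/(wd).
\end{equation}
The equations $D_xG=D_yG=0$ become
\begin{equation}\label{first}
Du(y)-Du(x)=Nd\,e,\qquad (1-t)Du(x)+tDu(y)=Dv(z)+\Phi\ell .
\end{equation}
Next we differentiate twice in the direction $(\xi_1,\xi_2,s/d)$. Put $\bar\xi=(1-t)\xi_1+t\xi_2$ and $\vartheta=\xi_2-\xi_1$, so that $z$ has velocity $\bar\xi+se$ and acceleration $2s\vartheta/d$. Using \eqref{first}, we obtain the fundamental inequality
\begin{equation}\label{second}
\begin{aligned}
(Z+\Psi D^2\zeta)[\bar\xi+se]\ge{}&(1-t)X[\xi_1]+tY[\xi_2]+2Ns\,e\cdot\bar\xi+Ms^2\\
&+2\{(1-2t)N-\Phi_{td}/d\}\,s\,e\cdot\vartheta\\
&-\Phi_{dd}(e\cdot\vartheta)^2-(\Phi_d/d)\{|\vartheta|^2-(e\cdot\vartheta)^2\}\\
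&-2\{\Phi_t\,s/d+\Phi_d\,e\cdot\vartheta\}\,\ell\cdot(\bar\xi+se).
\end{aligned}
\end{equation}
We have suppressed the term $-\eps'(|\xi_1|^2+|\xi_2|^2+s^2/d^2)$. As $\eps'$ is chosen after the maximum point, it can always be included in the error terms below. If $\Psi_d>0$ and $d\Psi_{dd}\le2\Psi_d$, the choice $\bar\xi=0$, $s=0$ gives $tX+(1-t)Y\le(2N+1)I$. Hence, by \eqref{trace},
\begin{equation}\label{XY}
|X|+|Y|\le C(N+1)/w,
\end{equation}
where $C$ depends only on $n$ and a bound for $A$.

To exploit \eqref{second} we need two matrix inequalities. The first says that a gain of rank one pays for a small multiple of $W^2$.

\begin{lem}\label{absorb}
Let $W\in\bar\Ga_k$, $|W|\le C_1$, and let $P\ge0$ have rank one, with $|P|\ge\kappa>0$. Then for $0\le\eps\le\eps_0(n,C_1,\kappa)$,
$$W+P-\eps W^2\in\bar\Ga_k,\qquad S_k(W+P-\eps W^2)\ge S_k(W).$$
\end{lem}

\begin{lem}\label{gain}
Given $0<\alpha_1<\alpha_2<1$ and $C_1$, there exists $\eps>0$, depending also on $n$, with the following property. Let $0<\mu\le M$, $0\le N\le\frac12(1+\alpha_1)M$, $|e|=1$, $|b-Ne|\le\eps M$, and let $\bar W\in\bar\Ga_k$, $|\bar W|\le C_1M$. Suppose that the symmetric matrix $V$ satisfies
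\begin{equation}\label{form}
V[\xi+se]\ge\bar W[\xi]+\mu|\xi|^2-\frac\eps M\{|\bar W\xi|^2+(b\cdot\xi)^2\}+2s\,b\cdot\xi+Ms^2
\end{equation}
for all $\xi\in\RR^n$, $s\in\RR$. Then $V\in\Ga_k$ and
\begin{equation}\label{concl}
S_k(V)\ge c_nM\mu^{k-1},\qquad S_k(V)\ge\min\{\eps M^k,\ \alpha_2^{-2}S_k(\bar W)\},
\end{equation}
where $c_n>0$ depends only on $n$.
\end{lem}

\noindent{\bf Proofs.} For Lemma \ref{jets} we use the tools in the appendix of \cite{CIL}. Subtract a quartic to make the maximum strict, and replace $u$ and $v$ by sequences of sup- and inf-convolutions. The resulting functions $G_j$ are semiconvex near the maximum, by the monotonicity of $\hat\zeta$. The maps from $\OO$ to $x$, $y$ and $z$ are submersions. So the theorems of Jensen and Aleksandrov give points $(x_j,y_j,t_j)\to(x,y,t)$ at which the three convolutions are twice differentiable, $DG_j\to0$ and $D^2G_j\le o(1)I$. Their gradients, and their Hessians $X_j,Y_j,Z_j$, satisfy \eqref{sub} and \eqref{super} at points tending to $x,y,z$.

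For $\Xi=(\xi_1,\xi_2,\tau)$ we have $D^2G_j[\Xi]=H_j[\Xi]-\kappa_jZ_j[\pi_j\Xi]$. Here $\pi_j$ is the differential of $z$, the numbers $\kappa_j\ge1$ are bounded, and $H_j$ differs from $(1-t_j)X_j[\xi_1]+t_jY_j[\xi_2]$ by a bounded form. Restricting to $\ker\pi_j$ and using \eqref{trace}, we see that $X_j$ and $Y_j$, and hence $H_j$, are bounded. For large $j$ we have $H_j-\eps'I\le-\frac12\eps'I$ on $\ker\pi_j$. Consequently
$$\kappa_jZ_j'[\xi]=\max\{H_j[\Xi]-\eps'|\Xi|^2:\ \pi_j\Xi=\xi\}$$
defines a bounded sequence of matrices $Z_j'\le Z_j$. Replacing $Z_j$ by $Z_j'$ and passing to the limit along a subsequence, we obtain Lemma \ref{jets}.

\medskip
To prove Lemma \ref{absorb}, we first check that in $\Ga_k$,
\begin{equation}\label{alg}
F_i\lambda_i^2\le9k|\lambda|^2\min_jF_j,\qquad i=1,\dots,n.
\end{equation}
Let $F_j$ be the minimum, let $i\ne j$, and write $s_m=S_m(\lambda|ij)$. Newton's inequality, which holds for all real vectors, gives $s_{k-2}s_k\le\frac{k-1}ks_{k-1}^2$. Therefore
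$$F_iF_j=s_{k-2}S_k(\lambda)+s_{k-1}^2-s_{k-2}s_k\ge s_{k-1}^2/k.$$
From the identity $\lambda_iF_i-\lambda_jF_j=(\lambda_i-\lambda_j)s_{k-1}$ we get $|\lambda_i|F_i\le3|\lambda|(kF_iF_j)^{1/2}$, which is \eqref{alg}.

By scaling, monotonicity and continuity we may assume that $W\in\Ga_k$, $|W|\le1$ and $P=\kappa\,q\otimes q$, with $|q|=1$, $\kappa\le1$. For $0\le\tau\le1$ and $\eps\le1/2$, put $W_\tau=W+\tau(P-\eps W^2)$. Since $(I-\tau\eps W)W=W_\tau-\tau P$, we have $W^2\le8W_\tau^2+8q\otimes q$. As long as $W_\tau\in\Ga_k$, it follows from \eqref{alg}, with $F=DS_k(W_\tau)$, that $\tr(FW^2)\le C(n)F[q]$. Thus
$$\frac d{d\tau}S_k(W_\tau)\ge(\kappa-C(n)\eps)F[q]\ge0$$
for small $\eps$. In particular $W_\tau$ cannot reach $\partial\Ga_k$, and Lemma \ref{absorb} follows.

\medskip
In Lemma \ref{gain} we may take $M=1$. Constants $C$ will depend on $n,\alpha_1,\alpha_2,C_1$. Set
$$\alpha'=\tfrac12(\alpha_1+\alpha_2),\qquad\theta=\tfrac12(1+\alpha'),\qquad m=\frac{1+\alpha_1}{1+\alpha'}\in(\tfrac12,1),$$
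so that $N\le\theta m$, and
\begin{gather*}
V_0=\bar W+\mu I-\eps(\bar W^2+b\otimes b),\qquad q=b-V_0e,\\
D=2b\cdot e-V_0[e]-m,\qquad h=m-b\cdot e.
\end{gather*}
Replacing $\xi$ by $\xi-se$ in \eqref{form} gives
$$V[\xi]\ge V_0[\xi]+2s\,q\cdot\xi-(D-1+m)s^2.$$
Hence $D\ge1-m$, and the choice $s=q\cdot\xi/D$ shows that
$$V\ge W:=V_0+P,\qquad P:=q\otimes q/D.$$
We have $q\cdot e=D+h$. So for small $\eps$ the numbers $D$, $h$ and $|q|$ all lie between $1/C$ and $C$. Moreover $We-b=hq/D$ and $W[e]-m=h^2/D$, whence
\begin{equation}\label{P}
P=\frac{(We-b)\otimes(We-b)}{W[e]-m},\qquad W[e]-m\ge\frac1C .
\end{equation}

From $(1+\eps\,b\cdot e)b=q+\bar We-\eps\bar W^2e+\mu e$ we infer that $b\otimes b\le C(P+\bar W^2+\mu I)$. Fix $\kappa\in(0,1)$. For $\eps$ small, depending on $\kappa$, we then have
$$W_1:=V_0+\kappa P\ge\bar W+\tfrac\kappa2P-C\eps\bar W^2+\tfrac\mu2I.$$
By Lemma \ref{absorb}, $W_1-\frac\mu2I\in\bar\Ga_k$ and $S_k(W_1)\ge S_k(\bar W)$. As $V\ge W\ge W_1$, all three matrices lie in $\Ga_k$, and it is enough to prove \eqref{concl} for $W$. Expanding $S_k((W-\frac\mu2I)+\frac\mu2I)$ in powers of $\mu$ and keeping the two highest, we obtain $S_k(W)\ge c(n)\mu^{k-1}\tr W$. Since $\tr W\ge W[e]\ge\frac12$, this is the first inequality.

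For the second we may suppose that $S_k(W)\le\eps$. Take $W$ diagonal. If $\lambda_i>m$, then, as in \cite{CW},
\begin{equation}\label{large}
\lambda_iF_i\ge(1-\kappa)S_k(W)
\end{equation}
for small $\eps$. Indeed $S_k(W)=\lambda_iF_i+S_k(\lambda|i)$. If the last term is positive, Maclaurin's inequality bounds it by $CF_i^{k/(k-1)}\le CS_k(W)^{k/(k-1)}$. For $\lambda_i>m$ we also have
$$(\lambda_i-N)^2\ge(\lambda_i-\theta m)^2=(1-\alpha'^2)\lambda_i(\lambda_i-m)+(\alpha'\lambda_i-\theta m)^2 .$$
Therefore
$$\sum_{\lambda_i>m}\frac{(\lambda_ie_i-b_i)^2}{\lambda_i}\ge(1-\alpha'^2)\sum_{\lambda_i>m}(\lambda_i-m)e_i^2-C\eps\ge(1-\alpha'^2-C\eps)(W[e]-m).$$
Since $P$ has rank one, \eqref{P} and \eqref{large} now give
\begin{align*}
S_k(\bar W)\le S_k(W_1)&=S_k(W)-(1-\kappa)\tr(FP)\\
&\le\{1-(1-\kappa)^2(1-\alpha'^2-C\eps)\}S_k(W).
\end{align*}
The last factor is less than $\alpha_2^2$ if $\kappa$, and then $\eps$, are small. This proves Lemma \ref{gain}. \qed

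\section{Interior regularity}

Our main estimate is an analogue, for second differences, of the Pogorelov estimate in Lemma 3.3 of \cite{T}. We keep the normalisation of Section 2 and treat two situations together:

\smallskip
(a) $A$ is regular, $u_0$ is as in Theorem \ref{T1}, and $\eta_0=u_0-u$;

(b) $A$ is strictly regular, $\Om=B_\delta$, and $\eta_0=\delta^2-|x|^2$.

\begin{lem}\label{main}
Assume {\rm(a)} or {\rm(b)}. Let $u\in C^{0,1}(\bar\Om)$, $|u|_1\le C_0$, satisfy $f_-\le S_k(\MM u)\le f_+\le\Lambda$. Let $0<\alpha<1$ and suppose that either

{\rm(i)} $f_-(x)\ge\sigma f_+(x')>0$ for $|x-x'|\le r_0$, where $\alpha^2<\sigma\le1$ and $r_0>0$; or

{\rm(ii)} we are in case {\rm(b)} and $\alpha=1/(2k-1)$.

\noindent Then if $\delta\le\delta_0(n,k,g,A,C_0,\alpha,\sigma)$, we have
\begin{equation}\label{est}
u(z+h)+u(z-h)-2u(z)\le C\eta_0(z)^{-12/\alpha}|h|^{1+\alpha}
\end{equation}
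whenever $[z-h,z+h]\subset\Om$, where $C$ depends also on $\Lambda$ and $r_0$.
\end{lem}

\begin{proof}
We first fix $\gamma\in(\frac12,1)$ and $0<\alpha_1<\alpha_2<1$ such that
\begin{equation}\label{gamma}
(1+\alpha)/\gamma<1+\alpha_1 .
\end{equation}
In case (i) we take $\gamma$ close to $1$, so that we can also have $\alpha_2^2<\sigma$. In case (ii) we take $\gamma=(2k+1)/(4k-2)$, for which $(1+\alpha)/\gamma=4k/(2k+1)<2$. Put $\nu=12/\alpha$.

We shall choose a large constant $K$, then $\delta_0\le1/K$, and finally a large constant $L$. In this proof $C$ depends only on the quantities listed for $\delta_0$, and not on $K,\delta,L$. The symbol $o(1)$ refers to $L\to\infty$. By splitting $\xi$ into components parallel and orthogonal to $q$, we have on bounded sets
\begin{equation}\label{A3}
D_{p_lp_m}A[\xi]\,q_lq_m\ge c_0|q|^2|\xi|^2-C|q|\,|q\cdot\xi|\,|\xi|,
\end{equation}
with $c_0=0$ in case (a) and $c_0>0$ in case (b).

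\medskip
\emph{Sliding.} Let $\phi=1-K|x|^2$, so that $\frac12\le\phi\le1$ and $|D\phi|\le2$. For $0\le m\le1$, adding $m\phi$ to a function lowers its Hessian by $2mKI$ and changes $A$ by at most $Cm$. Hence for $K\ge C$,
\begin{equation}\label{slide}
S_k(\MM(u+m\phi))\le f_+,\qquad\text{and $u_0-m\phi$ is admissible in case (a).}
\end{equation}
Let $G_m$ be the function \eqref{G} with
$$v=u+m\phi,\qquad\Psi=Lw^\gamma d^{1+\alpha},\qquad\zeta=\eta^{-\nu}\exp(-K|z|^2).$$
Here $\eta=u_0-v$ in case (a), $\eta=\eta_0$ in case (b), and $G_m=-\infty$ where $\eta(z)\le0$. It suffices to prove that $G_0\le0$, so we suppose the contrary.

Write $\rho=wd$. Wherever $G_m\ge0$, the Lipschitz bound gives $\Phi+m/2\le2C_0\rho$, and so $d^\alpha\le C\eta^\nu/L$. We also have $\eta\le\min\{1,C\operatorname{dist}(z,\partial\Om)\}$. For large $L$ and $m>0$, the sets $\{G_m\ge0\}$ are therefore compact in $\OO$. They decrease with $m$, are non-empty for small $m$, and are empty for $m=1$ if $\delta_0$ is small. Thus for some $m\in(0,1)$ the function $G_m$ has a zero maximum in $\OO$. We apply Lemma \ref{jets} at this point. From \eqref{MN},
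$$M=\gamma\{2w+(1-\gamma)(1-4w)\}\frac\Phi{\rho^2},\qquad N=(1+\alpha)\frac{w\Phi}{\rho^2}\le\frac{1+\alpha}{2\gamma}M .$$
Since $\Phi\le C\rho$ and $N\ge L\eta^{-\nu}/C$, we have
\begin{equation}\label{sizes}
\begin{gathered}
d/\eta^2=o(1),\qquad1/(N\eta)=o(1),\qquad|\ell|\le C/\eta,\qquad\Phi/C\le M\rho^2\le\Phi,\\
M\Phi+K\Phi+Nd+|\Phi_t|/d+|\Phi_{td}|\le C.
\end{gathered}
\end{equation}
By \eqref{XY}, $|X|+|Y|\le CM$. We write $A_x,A_y,A_z$ for the values of $A$ at the one-jets of $u,u,v$ at $x,y,z$, and $D_pA$ for the derivative at the last of these.

\medskip
\emph{The cut-off function.} We have $\nu D\eta/\eta=-\ell-2Kz$, with $K|z|\le1$, and
$$D^2\zeta/\zeta=\ell\otimes\ell+\nu\eta^{-2}D\eta\otimes D\eta-\nu\eta^{-1}D^2\eta-2KI.$$
In case (a), Taylor's formula and \eqref{A3} give the following matrix form of inequality (3.8) in \cite{T}:
$$D^2\eta[\xi]\ge\{E^{-1}(\MM u_0-\MM v)E^{-1}+D\eta\cdot D_pA\}[\xi]-C\eta|\xi|^2-C|D\eta\cdot\xi|\,|\xi| .$$
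Here and below $E=E(z)$. With $\tau=\nu\Phi/\eta=o(1)$, Cauchy's inequality then yields
\begin{equation}\label{left}
Z+\Psi D^2\zeta\le E^{-1}VE^{-1}+J,
\end{equation}
where
\begin{align*}
V&=(1+\tau)\MM v(z)-\tau\MM u_0(z),\\
J&=A_z+\Phi\{\ell\cdot D_pA+(1+3/\nu)\,\ell\otimes\ell-(2K-C)I\}.
\end{align*}
In case (b), \eqref{left} holds with $\tau=0$, provided we add $C\Phi\eta^{-1}I$ to $J$. In both cases
\begin{equation}\label{J}
|Je\cdot\bar\xi|\le C(|\bar\xi|+|\ell\cdot\bar\xi|),\qquad|J[e]|\le C.
\end{equation}

\medskip
\emph{The choice of variations.} The term $\ell\otimes\ell$ in $J$ has the wrong sign. We compensate for it by rotating the variations at $x$ and $y$, much as in the variable radius construction of \cite{C1}. Put $a=Ee$ and $l=E\ell$. Define a skew matrix $\omega$ and a path of matrices $\Theta$ by
$$\omega\xi=d\{(a\cdot\xi)l-(l\cdot\xi)a\},\qquad\Theta(r)=E(z+rde)\exp(r\omega),\quad-t\le r\le1-t.$$
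As $|\omega|\le Cd/\eta$, we have $\Theta'=E\omega+O(d)$ and $\Theta''=O(d^2/\eta^2)$. Consequently
$$Q:=\{(1-t)\Theta(-t)+t\Theta(1-t)\}^{-1}E\quad\text{satisfies}\quad|Q-I|\le C\frac{wd^2}{\eta^2}=o(1)\rho.$$
For $\xi\in\RR^n$ we use $\xi_1=\Theta(-t)Q\xi$ and $\xi_2=\Theta(1-t)Q\xi$ in \eqref{second}. Then $\bar\xi=E\xi$ and
$$\vartheta/d=-(l\cdot\xi)E^2e+O(|\xi|+|a\cdot\xi|/\eta).$$
In particular $|\vartheta|\le CdR$, where
$$R:=|\xi|+|l\cdot\xi|+|a\cdot\xi|/\eta\le C|\xi|/\eta.$$
Now $\Phi_{dd}\le\Phi_d/d=(1+\alpha)\Phi/d^2$ and $|E^2e-e|\le C\delta$. So for small $\delta_0$, the terms in the last two lines of \eqref{second} which do not contain $s$ are bounded below by
\begin{equation}\label{rot}
\begin{aligned}
-(1+\alpha)\Phi&\{|\vartheta/d|^2+2(e\cdot\vartheta/d)(l\cdot\xi)\}\\
&\ge\Phi\{(1+\tfrac\alpha2)(l\cdot\xi)^2-C|\xi|^2-C\eta^{-2}(a\cdot\xi)^2\}.
\end{aligned}
\end{equation}

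\medskip
\emph{The matrix $A$.} We have
$$(1-t)X[\xi_1]+tY[\xi_2]=\bar W[Q\xi]+(1-t)A_x[\xi_1]+tA_y[\xi_2],$$
where $\bar W$ is a convex combination of orthogonal conjugates of $\MM u(x)$ and $\MM u(y)$. Thus
\begin{equation}\label{Wbar}
\bar W\in\bar\Ga_k,\qquad|\bar W|\le CM,\qquad S_k(\bar W)\ge\min\{f_-(x),f_-(y)\}.
\end{equation}
By \eqref{first}, $|A_y-A_x|\le CNd$. Since $\xi_1=\bar\xi-t\vartheta$ and $\xi_2=\bar\xi+(1-t)\vartheta$, replacing $\xi_1,\xi_2$ by $\bar\xi$ in the terms containing $A$ causes an error of at most
$$Cw(Nd|\xi||\vartheta|+|\vartheta|^2)\le C\Phi R|\xi| .$$
The segment joining the one-jets of $u$ at $x$ and $y$ has direction $(de,O(d),Nde)$. Because the maximum of $G_m$ is zero, its point with parameter $t$ is exactly $(z,v(z)+\Phi,Dv(z)+\Phi\ell)$. At this point $A$ equals $A_z+\Phi\ell\cdot D_pA+O(\Phi)$, as $\Phi|\ell|^2\le C$. We apply Taylor's formula along the segment, using \eqref{A3} and $wNd^2=(1+\alpha)\Phi$, and find
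\begin{equation}\label{Aterm}
\begin{aligned}
(1-t)A_x[\xi_1]+tA_y[\xi_2]\ge{}&(A_z+\Phi\ell\cdot D_pA)[\bar\xi]\\
&+\Phi\{\tfrac{c_0}4N|\xi|^2-C(R+N|a\cdot\xi|)|\xi|\}.
\end{aligned}
\end{equation}

\medskip
\emph{Conclusion.} We insert \eqref{left}, \eqref{rot} and \eqref{Aterm} in \eqref{second}, and estimate the terms containing $s$ by \eqref{sizes} and \eqref{J}. The additional term of $J$ in case (b) is absorbed by $c_0N\Phi|\xi|^2/8$. Since $3/\nu=\alpha/4$, the result for $K\ge C$ is
\begin{equation}\label{almost}
V[\xi+sE^{-1}e]\ge\bar W[Q\xi]+\Phi H+2s\,b\cdot\xi+(M-C/\eta)s^2,
\end{equation}
where $b$ is a vector satisfying $|(b-Na)\cdot\xi|\le CR$ for all $\xi$, and
$$H=(K+\tfrac{c_0}8N)|\xi|^2+\tfrac\alpha4(l\cdot\xi)^2-C(R+N|a\cdot\xi|)|\xi|-C\eta^{-2}(a\cdot\xi)^2 .$$
As $1/\eta=o(1)N$, we have $|b-Na|=o(1)N$ and
$$R+N|a\cdot\xi|\le C(|b\cdot\xi|+|l\cdot\xi|+|\xi|).$$
So for $K\ge C$ and large $L$,
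$$H\ge(\tfrac K2+\tfrac{c_0}8N)|\xi|^2-\tfrac CK(b\cdot\xi)^2 .$$
From $|Q-I|=o(1)\rho$ and $M\rho^2\le\Phi$ we also have
$$\bar W[Q\xi]\ge\bar W[\xi]-o(1)\{|\bar W\xi|^2/M+\Phi|\xi|^2\}.$$
Recall that $\Phi\le C/M$, and rescale $s$ by a factor $1+O(\delta)$ so that $E^{-1}e$ is replaced by a unit vector. Then \eqref{almost} takes the form \eqref{form}, with
$$\mu=(\tfrac K4+\tfrac{c_0}8N)\Phi\le C,\qquad\eps=C/K+C\delta+o(1),$$
and with $M$ changed by a factor $1+O(\delta)+o(1)$. In view of \eqref{gamma} and \eqref{Wbar}, we can now fix $K$, and then $\delta_0$, so that Lemma \ref{gain} applies for all large $L$.

It follows that $V\in\Ga_k$. Then $(1+\tau)\MM v(z)$, which differs from $V$ by an element of $\bar\Ga_k$, is also in $\Ga_k$, and \eqref{super} gives
$$S_k(V)\le(1+o(1))f_+(z).$$
In case (i) we have $M\to\infty$ and $d\le r_0$, so \eqref{concl} and \eqref{Wbar} imply $\sigma\le(1+o(1))\alpha_2^2$. In case (ii), \eqref{concl} implies
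$$C\Lambda\ge M(N\Phi)^{k-1}\ge C^{-1}L^{2k-1}w^{(2k-1)\gamma-k-1}d^{(2k-1)\alpha-1}=C^{-1}L^{2k-1}w^{-1/2}.$$
Both are impossible for large $L$. Hence $G_0\le0$, and \eqref{est} is the case $t=1/2$.
\end{proof}

\noindent{\bf Remark 3.1.} The dependence of $A$ on $u$ contributes errors $C\Phi|\xi|^2$ of unknown sign. Absorbing them forces $K$ to be large, while the proof also needs $K|z|$ to be bounded. As in \cite{T}, it is the smallness of the section that reconciles these requirements.

\medskip
The one-sided bound \eqref{est} implies a local $C^{1,\alpha}$ bound. Indeed $\Delta u\ge-C$ by \eqref{trace} and \eqref{sub}. Let $\varrho_r$ be a radial mollifier at scale $r$. Locally we then have $u-Cr^2\le u*\varrho_r\le u+Cr^{1+\alpha}$. The functions $u_r=u*\varrho_r*\varrho_r$ satisfy
$$u_r-u_{r/2}=(u*\varrho_r-u*\varrho_{r/2})*(\varrho_r+\varrho_{r/2}),$$
so $|D^j(u_r-u_{r/2})|\le Cr^{1+\alpha-j}$ for $j=0,1,2$. Summation over dyadic $r$ gives the assertion. For $\alpha=1$, semiconcavity and $\Delta u\ge-C$ give a $C^{1,1}$ bound directly.

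Next we pass from exponents close to $1$ to the exponent $1$. No structure condition on $A$ is needed here. For smooth data, a result of this kind was proved by Urbas \cite{U2}.

\begin{lem}\label{C11}
Let $0<\beta\le1/2$ and $\mu=\beta/(20k+30)$. Let $\Om\subset B_\delta$ be a ball, and let $u\in C^{1,1-\mu}(\bar\Om)$ satisfy $S_k(\MM u)=f$, where $f\in C^{0,\beta}(\bar\Om)$ is positive. Then $u\in C^{1,1}(\Om)$, with interior bounds depending only on $n,k,g,A,\beta,\inf f$, the radius and the stated norms.
\end{lem}

\begin{proof}
We regard $A(\cdot,u,Du)$ as a given function $A(x)\in C^{0,\beta}$. Write $\Om=B_r(x_0)$ and $\eta=r^2-|z-x_0|^2$. In \eqref{G} take
$$v=u,\qquad\zeta=L/\eta,\qquad\Psi=w(2d^2-d^{2+\mu})+w^{1/2}d^{2+2\mu}.$$
Again it is enough to show that $G\le0$ for large $L$. Wherever $G>0$ we have $\Phi\le Cwd^{2-\mu}$, so that
\begin{equation}\label{poly}
1\le\zeta\le Cd^{-\mu},\qquad w\ge d^{6\mu}/C.
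\end{equation}
In particular $d/\eta=o(1)$ as $L\to\infty$, and a positive supremum of $G$ is attained in $\OO$. At such a maximum,
\begin{align*}
M&=\zeta\{4-2d^\mu+\tfrac14w^{-3/2}d^{2\mu}\},\\
N&=\zeta\{4-(2+\mu)d^\mu+(2+2\mu)w^{-1/2}d^{2\mu}\}.
\end{align*}
Hence $M-N\ge\zeta(\mu d^\mu-Cd^{2\mu})$. Put $R=d^{-9\mu}$. By \eqref{poly} and \eqref{XY} we have, for large $L$,
$$M-N\ge2/R,\qquad M+N+|X|+|Y|\le R.$$
Also $|\Phi_t||\ell|/d+|\Psi D^2\zeta|\le Cd^{1-3\mu}$.

Let $\bar X=(1-t)X+tY$ and $q=Ne-\bar Xe$. Taking $\xi_1=\xi_2=\xi-se$ in \eqref{second}, we obtain
$$Z[\xi]\ge\bar X[\xi]+2s\,q\cdot\xi-Ds^2-d^{1/2}|\xi|^2,\qquad D=2N-M-\bar X[e]+d^{1/2}.$$
Therefore $0\le D\le CR$ and $q\cdot e=D+M-N-d^{1/2}\ge1/R$. Choosing $s=q\cdot\xi/(CR)$, and using the H\"older continuity of $A$, $E$ and $f$, we find
\begin{equation}\label{last}
\MM v(z)\ge\bar W+P-Cd^\beta I .
\end{equation}
Here $P\ge0$ has rank one and $|P|=R^{-3}/C$, while $\bar W=(1-t)\MM u(x)+t\MM u(y)$ satisfies $\bar W\in\Ga_k$, $|\bar W|\le CR$ and $S_k(\bar W)\ge f(z)-Cd^\beta$.

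At $\bar W$ we have $F_i\le CR^{k-1}$. From $kS_k=\sum F_i\lambda_i$ and \eqref{alg} it follows that $\min F_i\ge R^{-k-1}/C$. So for $0\le\tau\le Cd^\beta$,
$$S_k(\bar W+P-\tau I)\ge f(z)+R^{-k-4}/C-CR^{k-1}d^\beta>f(z),$$
because $9\mu(2k+3)<\beta$. The right hand side of \eqref{last} therefore lies in $\Ga_k$ and has $S_k>f(z)$. This contradicts \eqref{super}.
\end{proof}

We can now prove Theorems \ref{T1} and \ref{T2}. The two assertions (i) follow from Lemma \ref{main} with constant $f_\pm$. For Theorem \ref{T2} we apply it in small balls about each point of $\Om'$. The sharpness is shown in Section 4.

For the assertions (ii), we now know that $f=B(\cdot,u,Du)$ is locally H\"older continuous, with estimates. Let $\mu$ be the exponent of Lemma \ref{C11} corresponding to $\beta/2$. We apply Lemma \ref{main}(i) with $f_\pm=f$, $\alpha=\sigma=1-\mu$ and $r_0$ small. For Theorem \ref{T2} this is done in small balls. For Theorem \ref{T1} we replace $u_0$ by the admissible function $u_0-m\phi$ of \eqref{slide}, $C_0$ by $C_0+3$, and $\Om$ by $\{u<u_0-m\phi\}\subset\subset\Om$, where $m>0$ is arbitrarily small. This is permitted because $\delta_0$ does not depend on $r_0$. We obtain $u\in C^{1,1-\mu}(\Om)$, so $f\in C^{0,\beta/2}(\Om)$. By Lemma \ref{C11}, $u\in C^{1,1}(\Om)$, and then $f\in C^{0,\beta}(\Om)$.

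The remaining steps are standard. Locally, $\MM u$ lies almost everywhere in a compact set $\mathcal K\subset\Ga_k$. On $\mathcal K$ the function $S_k^{1/k}$ agrees with the concave, uniformly elliptic operator
$$W\mapsto\min_{W'\in\mathcal K}\tr\{DS_k^{1/k}(W')\,W\}.$$
By the Evans-Krylov theorem and Caffarelli's perturbation theorem, (\cite{CC}, Theorems 6.6 and 8.1), solutions of such equations with H\"older continuous dependence on $x$ are in $C^{2,\beta'}$, for some $\beta'\in(0,\beta)$. The difference $u(\cdot+h)-u$ then solves a linear uniformly elliptic equation with $C^{0,\beta'}$ coefficients, whose right hand side has $C^{0,\beta'}$ norm $O(|h|^{\beta-\beta'})$. By the linear Schauder estimates, the second differences of $D^2u$ are $O(|h|^\beta)$. As $\beta<1$, this gives $u\in C^{2,\beta}(\Om)$. Every step is quantitative, so the stated bounds follow. \qed

\section{More on continuous solutions}

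\noindent{\bf 4.1 Gradient bounds.} The Lipschitz hypothesis in our theorems is automatic in the interior when $A$ has quadratic growth. The proof follows the method of \cite{IL}. For the conformal Hessian, related results were obtained in \cite{LNW1}.

\begin{lem}\label{lip}
Let $u\in C^0(\bar\Om)$ satisfy $0\le S_k(\MM u)\le\Lambda$, and suppose that $|A(x,u(x),p)|\le C_0(1+|p|^2)$. Then $u$ is locally Lipschitz, with interior bounds depending only on $n,k,g,C_0,\Lambda$, $\operatorname{osc}u$ and the distance to $\partial\Om$.
\end{lem}

\begin{proof}
We first show that if $W\in\bar\Ga_k$, $|e'|=1$, $q=We'$ and $h=-W[e']>0$, then
\begin{equation}\label{neg}
W+\frac{q\otimes q}h-\frac h{2n}I\in\bar\Ga_k .
\end{equation}
We may assume $W\in\Ga_k$. For $0\le\tau\le\frac12$ put $U_\tau=W+\tau q\otimes q/h$ and $W_\tau=U_\tau-\tau hI/n$. Then $U_\tau e'=(1-\tau)q$ and $U_\tau[e']=-(1-\tau)h$. Suppose that $W_\tau\in\Ga_k$, and diagonalise it. If an eigenvalue $\mu_i$ of $U_\tau$ is negative, then so is the corresponding eigenvalue $\lambda_i$ of $W_\tau$. In that case $F_i\ge S_{k-1}(W_\tau)\ge\tr F/n$. By Cauchy's inequality,
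$$F[q]\ge\frac{\tr F}{n(1-\tau)^2}\sum_{\mu_i<0}\mu_i^2(e_i')^2\ge\frac{h^2}n\tr F .$$
Thus $S_k(W_\tau)$ is non-decreasing, so $W_{1/2}\in\Ga_k$, and \eqref{neg} follows.

Now take a small ball $B_r(x_0)\subset\Om$, on which $E$ may be assumed close to $I$. Let $\psi(d)=K^{-1}\log(1+Ld)$, so that $\psi''=-K\psi'^2$ and $Kd\psi'\le1$. It suffices to show that, for suitable $K$ and $L$,
$$u(x)-u(y)-\psi(|x-y|)-8r^{-2}(\operatorname{osc}u)|y-x_0|^2\le0$$
for $x,y\in\bar B_r(x_0)$. At a positive maximum we would have $0<Ld\le\exp(K\operatorname{osc}u)$ and $|y-x_0|<r/2$. As $L\to\infty$ with $K$ fixed, the maximum is therefore interior and $\psi'\to\infty$.

The theorem on sums, (\cite{CIL}, Theorem 3.2), gives augmented Hessians $W$ at $x$ and $V$ at $y$, satisfying \eqref{sub} and \eqref{super} respectively. Let $e'$ be a unit vector with $E(x)e'$ parallel to $x-y$. The variations $E(x)(\xi+se')$ and $E(y)\xi$ yield, for large $L$,
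$$V[\xi]\ge W[\xi+se']+\psi'^2\{(K/2-C)s^2-C|\xi|^2\},$$
with $C$ independent of $K$. Let $K\ge4C$. Taking $\xi=0$ shows that $h=-W[e']\ge K\psi'^2/4$. Taking $s=q\cdot\xi/h$ then shows that $V\ge W+q\otimes q/h-C\psi'^2I$. By \eqref{neg}, $V-\psi'^2I\in\bar\Ga_k$ if $K$ is large. Hence $\psi'^{2k}\le\Lambda$, which fails for large $L$.
\end{proof}

\noindent{\bf 4.2 The $k$-Hessian equation.} For $A=0$ we obtain the Schauder theory in arbitrary bounded domains.

\begin{cor}\label{hess}
Let $\Om$ be a bounded domain and let $u\in C^0(\bar\Om)$ be a solution of
$$S_k(D^2u)=B(\cdot,u,Du),$$
where $B>0$ and either $B$ is bounded or $u$ is locally Lipschitz. Suppose that $u<u_0$ in $\Om$ and $u=u_0$ on $\partial\Om$, for some admissible $u_0\in C^2(\Om)\cap C^0(\bar\Om)$. Then $u\in C^{1,\alpha}(\Om)$ for all $\alpha<1$. If $B$ is locally $C^{0,\beta}$, $0<\beta<1$, then $u\in C^{2,\beta}(\Om)$. In particular these conclusions hold when $u=0$ on $\partial\Om$.
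\end{cor}

\begin{proof}
By Lemma \ref{lip}, $u$ is Lipschitz on each set $\{u<u_0-h\}$, $h>0$. We work on this set, with $u_0-h$ in place of $u_0$. The scaling $u\mapsto ru(\cdot/r)$ preserves gradient bounds and the ratio $\Lambda/\Lambda_0$, and makes the diameter as small as we wish. Thus Theorem \ref{T1} applies. Once $u\in C^1$, the function $B(\cdot,u,Du)$ is continuous, and Lemma \ref{main}(i) applies with any $\sigma<1$. If $u=0$ on $\partial\Om$, then $u$ is subharmonic and non-constant, so we may take $u_0=0$.
\end{proof}

\noindent{\bf 4.3 Conformal geometry.} Let $g$ be a smooth metric on a manifold of dimension $n\ge3$, with Schouten tensor $P_g$. The Schouten tensor of $\tilde g=e^{-2u}g$ is
$$P_{\tilde g}=P_g+\nabla^2u+du\otimes du-\tfrac12|du|_g^2\,g .$$
In local coordinates, the equation $S_k(\tilde g^{-1}P_{\tilde g})=f$ in the cone $\bar\Ga_k$ is therefore of the form \eqref{eq}, with $B=fe^{-2ku}$. The matrix $A$ has quadratic growth and is strictly regular, since
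$$D_{p_lp_m}A[\xi]\,q_lq_m=|q|_g^2|\xi|_g^2-2(q\cdot\xi)^2 .$$
Local second derivative estimates for smooth solutions, in terms of the $C^2$ norm of $f$, are due to Guan and Wang \cite{GW} and Chen \cite{Ch}. On Euclidean domains, Duncan and Nguyen \cite{DN} extended them to $W^{2,p}$ solutions with $p>kn/2$. Lemma \ref{lip}, Theorem \ref{T2} and linear theory now give the following.

\begin{cor}\label{conf}
Let $u$ be continuous and $\tilde g=e^{-2u}g$. If $0\le S_k(\tilde g^{-1}P_{\tilde g})\le\Lambda$ in the viscosity sense, then $u\in C^{1,1/(2k-1)}$. If $S_k(\tilde g^{-1}P_{\tilde g})=f$, with $f>0$ and $f\in C^{0,\beta}$, $0<\beta<1$, then $u\in C^{2,\beta}$. If moreover $f$ is smooth, then so is $u$.
\end{cor}

Consequently the classification by Li and Li \cite{LL} of the entire solutions of $S_k(\tilde g^{-1}P_{\tilde g})=1$ on $\RR^n$ is valid for continuous viscosity solutions. For these operators, this removes the hypothesis of approximability by $C^{1,1}$ solutions in \cite{LNW2}.

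Finally we verify the sharpness asserted in Theorem \ref{T2}. Take $E=I$ and $A=\frac12|p|^2I-p\otimes p$, which is the flat conformal case. For small $\eps>0$ let
$$u_\eps=\eps^2|x|^2+\eps\,(x_1^2+\eps^{4k-2})^{1/2},\qquad x\in B_1 .$$
Then $|Du_\eps|\le2\eps$ and
$$0\le\MM u_\eps\le6\eps^2I+\eps^{2-2k}e_1\otimes e_1 ,$$
so that $0\le S_k(\MM u_\eps)\le C(n)$. On the other hand, $D_1u_\eps$ increases by at least $\eps/\sqrt2$ between $0$ and $\eps^{2k-1}e_1$. Hence the $C^{1,\alpha}$ norms of $u_\eps$ on $B_{1/2}$ are unbounded for every $\alpha>1/(2k-1)$.

\end{document}
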